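\documentclass{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\DeclareMathOperator{\ord}{ord}

\title{Tight Parameterized Inapproximability of Densest $k$-Subgraph\\ from Worst-Case Hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Manurangsi, Rubinstein and Schramm (ITCS 2021) proved that no fixed-parameter tractable algorithm approximates Densest $k$-Subgraph within a factor $o(k)$, even on graphs that contain a $k$-clique. This ratio is optimal. Their proof needs an average-case assumption, the Strongish Planted Clique Hypothesis (SPCH).

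We prove the same lower bound from either of two worst-case hypotheses. The first has no gap in it: it says that one of Max-Cut, Max-$q$-SAT and Subset Sum has no $2^{o(n)}$-time algorithm. The second says that constraint satisfaction with $k$ variables, alphabet size $n$ and some constant gap has no $f(k)\cdot n^{o(k)}$-time algorithm. SPCH implies the second hypothesis, so our theorem contains the earlier one. Under the same hypotheses we rule out $o(\sqrt{k})$-approximations for Smallest $k$-Edge Subgraph, Steiner $k$-Forest and Directed Steiner Network.
\end{abstract}

\section{Introduction}

Tight lower bounds for parameterized approximation have usually been derived from hypotheses that supply a gap, or randomness, from the outset. The most widely used of these was Gap-ETH. The recently reported subexponential algorithms for 3-SAT~\cite{Ope26a,Cla26} refute both it and the Exponential Time Hypothesis (ETH), so it has become pressing to find out which of these lower bounds have other foundations. We address this question for Densest $k$-Subgraph, where the input is a graph and an integer $k$, and the task is to choose $k$ vertices spanning as many edges as possible.

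\paragraph{The planted clique bound.}
Choosing $\lfloor k/2\rfloor$ arbitrary edges gives an $O(k)$-approximation. Manurangsi, Rubinstein and Schramm~\cite[Theorem~2]{MRS21} showed that no fixed-parameter tractable (FPT) algorithm achieves ratio $o(k)$. They assume SPCH, which states that for some $\delta\in(0,\frac12)$, no $n^{o(\log n)}$-time algorithm distinguishes $\mathcal{G}(n,\frac12)$ from the same graph with a planted $\lceil n^\delta\rceil$-clique. The ratio cannot be improved, but the assumption can: it concerns one particular input distribution, and the proof depends on the independence of the edges. To our knowledge, the best published ratio under a worst-case assumption was $k^{o(1)}$, and it relied on Gap-ETH~\cite{CCK17}.

\subsection*{Two Worst-Case Hypotheses}

Our first hypothesis concerns exact algorithms. It holds as soon as any one of the listed problems is hard.

\begin{hypothesis}\label{hyp:exact}
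At least one of the following problems has no randomized $2^{o(n)}$-time algorithm: Max-Cut on $n$-vertex graphs; Max-$q$-SAT on $n$ variables, for some fixed $q$; Subset Sum on $n$ integers of $n^{O(1)}$ bits.
\end{hypothesis}

Here $n$ counts vertices or variables, and instances may be dense. The refutations of ETH are not known to affect this hypothesis; see~\cite[Section~11]{Ring26}. The fastest known algorithm for Subset Sum, for example, takes time $O(2^{0.49n})$~\cite{Ope26b}.

A \emph{$q$-CSP} has $k$ variables with values in $[n]$ and a nonempty family of $q$-element sets of variables, each carrying an arbitrary constraint. It is \emph{$\eps$-unsatisfiable} if every assignment violates at least an $\eps$ fraction of the constraints.

\begin{hypothesis}\label{hyp:gap}
There are $q\ge2$ and $\eps>0$ such that no randomized $f(k)\cdot n^{o(k)}$-time algorithm distinguishes satisfiable $q$-CSPs from $\eps$-unsatisfiable ones.
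\end{hypothesis}

This is the Parameterized Inapproximability Hypothesis (PIH) of~\cite{LRSZ20} with the brute-force exponent required to be optimal up to a constant factor.

\subsection{Our Contributions}

\begin{theorem}\label{thm:main}
Assume Hypothesis~\ref{hyp:exact} or Hypothesis~\ref{hyp:gap}. Then Densest $k$-Subgraph has no randomized $f(k)\cdot\poly(n)$-time $o(k)$-approximation, even when the input graph is promised to contain a $k$-clique.
\end{theorem}

The conclusion is that of~\cite[Theorem~2]{MRS21}, including perfect completeness. The assumption is at most as strong as theirs, by the following consequence of their work (see Appendix~\ref{app}).

\begin{proposition}\label{prop:spch}
SPCH implies Hypothesis~\ref{hyp:gap}.
\end{proposition}

The theorem carries over to three problems treated in~\cite{MRS21}. In \emph{Smallest $k$-Edge Subgraph} we seek the fewest vertices that span $k$ edges. In \emph{Steiner $k$-Forest} we seek a cheapest subgraph that connects $k$ of the given demand pairs. In \emph{Directed Steiner Network} we seek a cheapest subgraph of a digraph that connects all of $k$ given ordered pairs.

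\begin{corollary}\label{cor:others}
Assume Hypothesis~\ref{hyp:exact} or Hypothesis~\ref{hyp:gap}. Then none of these three problems has a randomized $f(k)\cdot\poly(n)$-time $o(\sqrt k)$-approximation.
\end{corollary}

The first two bounds are tight (see~\cite{GHNR10} for Steiner $k$-Forest), and the third nearly matches the $O(k^{1/2+\eps})$-approximation of~\cite{CEGS11}.

\subsection{Techniques}

For a fixed constant $D$ and an arbitrarily large $K$, we must produce graphs that either contain a $K$-clique or have at most $DK$ edges on any $K$ vertices. The exponent in the size of the graph must not depend on $K$. With a worst-case input, all randomness has to come from the reduction, and the clique has to survive it.

We pass through a problem that we call \emph{curve fitting}. It asks whether a polynomial curve $X(w)$ of degree $m$ satisfies $X(z_i)\in S_i$ for $K$ given lists $S_i$, or whether every such curve does so for fewer than $t$ lists. The evaluation points $z_1,\dots,z_K$ are \emph{independent indeterminates}. Multiplying by an indeterminate only shifts coefficients. As a result, a witness can be stored in $X$ so that each value $X(z_i)$ is shorter than the witness by a factor of nearly $m$, however large $K$ is. We show that either hypothesis makes curve fitting hard with $t$ independent of $K$.

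The values $X(z_i)$ span a space of dimension at most $m+1$. We join two list entries if a few random bilinear forms vanish on them. Making the forms vanish on an $(m+1)$-dimensional space has a cost independent of $K$, so the clique survives with inverse polynomial probability. Conversely, every small dense subgraph has a vertex whose neighbors span only $O(m^2)$ dimensions.

The main difficulty is that a list may have many entries in a low-dimensional space for irrelevant reasons. For example, it may contain $z_1v,z_2v,\dots,z_Kv$. To destroy such configurations we append to each entry a \emph{tag}, a vector of bounded-degree polynomials that completes the entry to a solution of a random linear system. Tags combine linearly, so the true curve can be tagged. The system is nearly tight, however, and every denominator in a linear dependency among tagged entries removes some of the remaining freedom. We show that any dependency that survives has a common denominator of bounded total degree. By the pigeonhole principle, many of the entries involved then lie on one curve.

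\subsection{Discussion and Open Questions}

One would most like to have Theorem~\ref{thm:main} under $\mathrm{FPT}\ne\mathrm{W}[1]$. We do not prove this. By the color-coding argument in Appendix~\ref{app}, W[1]-hardness of distinguishing a $k$-clique from $k^2/10$ edges would already make PIH W[1]-hard, which to our knowledge is open. Our reduction shows that it would suffice to prove W[1]-hardness of curve fitting with a suitable gap. We also do not know whether PIH alone, or the $n^{\Omega(k)}$ hardness of exact Clique, implies the conclusion of Theorem~\ref{thm:main}.

Our constant $D$ is doubly exponential in a power of $m$. We therefore do not recover from Hypothesis~\ref{hyp:exact} the $n^{\Omega(k)}$ running time bounds of~\cite{MRS21}. Their question about $n^{\Omega(1)}$-factor hardness also remains open.

\subsection{Other Related Works}

\paragraph{Parameterized inapproximability.}
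PIH was derived from ETH in~\cite{GLRSW24}, and a bound like Hypothesis~\ref{hyp:gap} was derived from Gap-ETH in~\cite{Man20}. For Clique, Chen, Laekhanukit and Zheng~\cite{CLZ26} proved W[1]-hardness of $k^{1-\eps}$-approximation, and the note~\cite{Lae26} rules out every $o(k)$ ratio if exact Clique needs time $n^{\Omega(k)}$. These two results bound the clique number in the soundness case, which leaves room for very dense subgraphs. Both use polynomial evaluations to enforce consistency, and the grid in Section~\ref{sec:csp} resembles the indexing in~\cite{Lae26}.

\paragraph{Sources of the tools.}
Karthik and Khot~\cite{KK25} proposed, as their Maximum Span Hypothesis, that it is hard to find many input vectors in a low-dimensional subspace. From a strengthening of it they obtain a constant factor for Densest $k$-Subgraph. Our intermediate instances are of this kind, and our tags play the role of subspace evasive sets~\cite{DL12}. Tagging a vector by a short preimage under a random matrix comes from linearly homomorphic lattice signatures~\cite{BF11}, although we use no cryptographic assumption. Random polynomials are a standard source of graphs without dense subgraphs~\cite{Buk15}. Our union bound over spans, rather than over vertex sets, is inspired by~\cite{ABS25}.

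\subsection*{Preliminaries and Notation}

As usual, $f$ and all approximation ratios are computable functions. Without this convention, our proofs still give running times $O(2^{\delta n})$ and $f(k)\cdot n^{\delta k+O(1)}$ for every fixed $\delta>0$.

We use integer parameters $m,t,K\ge1$ and a prime $p$, and we write $M=m+1$. The notation $O_*(\cdot)$ hides computable functions of $m,p,t,K$ and of the constants $q,\eps$. Let $R=\F_p[z_1,\dots,z_K]$, let $\LL$ be its field of fractions, and let $\deg_j$ denote the degree in $z_j$.

A \emph{curve} is a polynomial $X(w)=\sum_{j=0}^m x_jw^j$ with $x_j\in\LL^h$. It is \emph{integral} if all $x_j\in R^h$. A \emph{curve fitting instance of size $N$} consists of a dimension $h\le N$ and lists $S_1,\dots,S_K\subseteq R^h$. Each list has at most $N$ vectors, whose entries have degree at most $2m$ in each variable. A curve \emph{hits} $S_i$ if $X(z_i)\in S_i$. The instance is a \emph{yes-instance} if some integral curve hits all $K$ lists. It is a \emph{no-instance} if no curve hits $t$ of the lists.

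\section{From Curve Fitting to Dense Subgraphs}\label{sec:reduction}

This section proves the following theorem. The essential point is that neither $D$ nor the exponent of $N$ depends on $K$.

\begin{theorem}\label{thm:reduction}
There is a computable $D=D(m,p,t)$ with the following property. For every $K$, a randomized algorithm maps a curve fitting instance of size $N$ to a graph $G$ in time $O_*(N^{O(1)})$, with an absolute constant in the exponent. With probability at least $0.9$:
\begin{itemize}
\item (Completeness) for a yes-instance, $G$ contains a $K$-clique;
\item (Soundness) for a no-instance, every set $S$ of at most $K^2$ vertices spans at most $D|S|$ edges.
\end{itemize}
\end{theorem}

Set
\[
r=5M^2,\qquad \lambda=6r+1,\qquad d=\lambda m,\qquad \Theta=p^{\,rM2^{d+m}},\qquad D=t\Theta .
\]
Let $\cP\subseteq R$ consist of the polynomials of degree less than $d$ in each variable. Let $\cP_i\supseteq\cP$ be defined in the same way, except that the degree in $z_i$ need only be less than $d+m$. With $\Delta=md^{K-1}$, these $\F_p$-spaces have dimensions $\lambda\Delta$ and $(\lambda+1)\Delta$.

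Let $E=(r+1)(d+m)$, and let $\F=\F_p(\theta)$ be the extension of $\F_p$ of degree $E^K$. Define a ring homomorphism $\varphi:R\to\F$ by $\varphi(z_j)=\theta^{E^{j-1}}$, and apply it to vectors entrywise. It is injective on polynomials of degree less than $E$ in each variable. Considering minors, we obtain:
\begin{equation}\label{eq:ind}
\parbox{0.85\textwidth}{If at most $r+1$ vectors over $R$, with entries of degree less than $d+m$ in each variable, are independent over $\LL$, then their images under $\varphi$ are independent over $\F$.}
\end{equation}

Increasing $N$ by a factor $O_*(1)$, we may assume that it exceeds any given computable function of the parameters, and that $N=p^{s\Delta}$ with $s$ a multiple of $M^2E^K$. There are then integers $n_A,n_B$ such that
\[
|\cP^s|=N^{\lambda},\qquad |\cP_i^s|=N^{\lambda+1},\qquad |\F|^{n_A}=N^{\lambda-1},\qquad |\F|^{n_B}=N^{1/M^2}.
\]

\begin{framed}
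\noindent\textbf{Tagging and Bilinear Testing}\\
\textbf{Input:} lists $S_1,\dots,S_K\subseteq R^h$.\qquad \textbf{Output:} a graph $G$.
\begin{enumerate}
\item Choose $A\in\F^{n_A\times(h+s)}$ uniformly at random. If the $\F_p$-linear map $T:\cP^s\to\F^{n_A}$, $T(y)=A\varphi(0,y)$, is not onto, output $K$ isolated vertices and stop.
\item Let $V$ be the set of \emph{labels}: pairs $(i,v)$ with $i\in[K]$, $v\in S_i\times\cP_i^s$ and $A\varphi(v)=0$.
\item Choose $n_B$ independent uniformly random bilinear forms on $\F^{h+s}$. Join distinct labels $(i,v)$ and $(i',v')$ if every form vanishes on both $(\varphi(v),\varphi(v'))$ and $(\varphi(v'),\varphi(v))$.
\item Repeat Step 3 independently $5N$ times. Output the disjoint union of the resulting graphs and $K$ isolated vertices.
\end{enumerate}
\end{framed}

If $T$ is onto, then each $a\in S_i$ has exactly $N^2$ tags $y\in\cP_i^s$ with $A\varphi(a,y)=0$, and Gaussian elimination lists them. Hence $|V|\le KN^3$, and the running time is as claimed.

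\subsection{Completeness}

\begin{lemma}\label{lem:complete}
For a yes-instance, $G$ contains a $K$-clique with probability at least $1-1/N-\exp(-5)$.
\end{lemma}

\begin{proof}
We first show that $T$ is onto with probability at least $1-1/N$. Fix a nonzero $\F_p$-linear functional $\psi$ on $\F^{n_A}$. Then $\psi\circ T=0$ exactly when each of the last $s$ columns $u$ of $A$ satisfies $\psi(\varphi(\pi)u)=0$ for all $\pi\in\cP$. For $\pi\ne0$ we have $\varphi(\pi)\neq0$, so $u\mapsto\psi(\varphi(\pi)u)$ is a nonzero functional. Each column must therefore satisfy $\dim\cP$ independent linear conditions, and $\Pr[\psi\circ T=0]=N^{-\lambda}$. There are fewer than $N^{\lambda-1}$ choices of $\psi$, which proves the claim.

Suppose $T$ is onto and the integral curve $\sum_j x_jw^j$ hits every list. Choose $y_j\in\cP^s$ with $A\varphi(x_j,y_j)=0$, and put $v_i=\sum_{j=0}^m z_i^j(x_j,y_j)$. Then $v_i\in S_i\times\cP_i^s$ and $A\varphi(v_i)=0$, so $(i,v_i)$ is a label. All $K$ vectors $\varphi(v_i)$ lie in a subspace $U$ of dimension at most $M$. In one run of Step 3, all the forms vanish on $U\times U$ with probability at least $|\F|^{-n_BM^2}=1/N$, and then these labels form a clique. This fails in all $5N$ runs with probability at most $\exp(-5)$.
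\end{proof}

\subsection{Soundness}

The bulk of the work is to show that the labels of a no-instance avoid low-dimensional subspaces.

\begin{lemma}\label{lem:evasive}
For a no-instance, with probability $1-O_*(1/N)$ over $A$, no subspace of $\F^{h+s}$ of dimension at most $r$ contains $\varphi(v)$ for more than $D$ labels $(i,v)$.
\end{lemma}

To prove it, we classify linear dependencies among $D+1$ labels. A \emph{pattern} consists of a rank $\rho\in[r]$, indices $i_1,\dots,i_{D+1}\in[K]$, and coefficients $c_{ul}\in\LL$ for $u\in[D+1]$ and $l\in[\rho]$. It \emph{occurs} if there are labels $(i_u,v_u)$ such that $v_1,\dots,v_\rho$ are independent over $\LL$ and $v_u=\sum_l c_{ul}v_l$ for all $u$. Its \emph{solution space} is the $\F_p$-space
\[
Z=\Big\{(\pi_1,\dots,\pi_\rho)\in\cP_{i_1}\times\dots\times\cP_{i_\rho}\ :\ \sum_l c_{ul}\pi_l\in\cP_{i_u}\text{ for all }u\Big\}.
\]
The pattern is \emph{thin} if $\dim Z\le(\rho-\frac12)(\lambda+1)\Delta$.

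\begin{lemma}\label{lem:thin}
With probability $1-O_*(1/N)$, no thin pattern occurs.
\end{lemma}

\begin{proof}
By Cramer's rule, each coefficient of an occurring pattern is a quotient of two polynomials of degree less than $E$ in each variable. So only $O_*(1)$ patterns need to be considered. Fix a thin one.

If it occurs, then in each of the last $s$ coordinates, the entries of $v_1,\dots,v_\rho$ form an element of $Z$. The number of candidates for $(v_1,\dots,v_\rho)$ is thus at most $N^\rho|Z|^s\le N^{\rho+(\rho-1/2)(\lambda+1)}$. By~\eqref{eq:ind}, a candidate that is independent over $\LL$ satisfies $A\varphi(v_1)=\dots=A\varphi(v_\rho)=0$ with probability $N^{-(\lambda-1)\rho}$. The pattern therefore occurs with probability at most $N^{3\rho-(\lambda+1)/2}\le1/N$.
\end{proof}

The next lemma says that a pattern which is not thin has a small common denominator.

\begin{lemma}\label{lem:structure}
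If a pattern is not thin, there are a nonzero $g\in R$ and nonnegative integers $\gamma_1,\dots,\gamma_K$ with $\sum_j\gamma_j<d+m$ such that, for all $u,l,j$,
\[
gc_{ul}\in R\qquad\text{and}\qquad \deg_j(gc_{ul})\le\gamma_j+m\cdot\mathbf{1}[j=i_u].
\]
\end{lemma}

\begin{proof}
We homogenize, so that degree constraints become divisibility constraints. Let $\tilde R=\F_p[z_1,z_1',\dots,z_K,z_K']$. A \emph{form} of multidegree $\nu\in\Z^K$ is an element of $\tilde R$ that is homogeneous of degree $\nu_j$ in $(z_j,z'_j)$ for every $j$. Factors of nonzero forms are forms. For $c\in\LL$ and $\nu\in\Z^K$ put
\[
c^{[\nu]}=c(z_1/z_1',\dots,z_K/z_K')\prod_j(z_j')^{\nu_j}.
\]
This is a quotient of forms. It lies in $\tilde R$ exactly when $c\in R$ and $\deg_jc\le\nu_j$ for all $j$, where $\deg_j0=-\infty$.

Let $\bd_i\in\Z^K$ have entry $d+m-1$ in position $i$ and $d-1$ elsewhere. The map $\pi\mapsto\pi^{[\bd_i]}$ identifies $\cP_i$ with the forms of multidegree $\bd_i$. Write $\tilde c_{ul}=c_{ul}^{[\bd_{i_u}-\bd_{i_l}]}$ and $\tilde\pi_l=\pi_l^{[\bd_{i_l}]}$. Every $\pi\in Z$ satisfies
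\begin{equation}\label{eq:poly}
\sum_l\tilde c_{ul}\tilde\pi_l\in\tilde R\qquad\text{for all }u.
\end{equation}
Let $H$ be the least common denominator of all the $\tilde c_{ul}$. It is a form. Let $\gamma$ be its multidegree, and write $|\gamma|=\sum_j\gamma_j$.

Fix an irreducible factor $P$ of $H$. Choose $u$ with $\min_l\ord_P\tilde c_{ul}=-\ord_PH$, and define
\[
\mu_l=\max\{0,-\ord_P\tilde c_{ul},\dots,-\ord_P\tilde c_{u\rho}\},\qquad\mu_{\rho+1}=0 .
\]
Thus $\ord_PH=\mu_1\ge\dots\ge\mu_{\rho+1}=0$. We claim that if $\pi\in Z$ and $\pi_1=\dots=\pi_{l-1}=0$, then $P^{\mu_l-\mu_{l+1}}$ divides $\tilde\pi_l$. This is trivial if $\mu_l=\mu_{l+1}$. Otherwise $\ord_P\tilde c_{ul}=-\mu_l$, while~\eqref{eq:poly} gives $\ord_P(\tilde c_{ul}\tilde\pi_l)\ge-\mu_{l+1}$. The claim follows.

Let $H_l$ be the product of the powers $P^{\mu_l-\mu_{l+1}}$ over all irreducible factors $P$ of $H$, and let $\gamma^{(l)}$ be its multidegree. Then $\sum_l\gamma^{(l)}=\gamma$, and $H_l$ divides $\tilde\pi_l$ whenever $\pi\in Z$ and $\pi_1=\dots=\pi_{l-1}=0$. The forms of multidegree $\bd_{i_l}$ that are divisible by $H_l$ make up a space of dimension
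\[
\prod_j\max\{0,(\bd_{i_l})_j+1-\gamma^{(l)}_j\}\le(\lambda+1)\Delta\cdot\exp\Big(-\frac{|\gamma^{(l)}|}{d+m}\Big).
\]
Here we used that the numbers $(\bd_{i_l})_j+1$ are at most $d+m$ and have product $(\lambda+1)\Delta$. Filter $Z$ by the subspaces $\{\pi_1=\dots=\pi_{l-1}=0\}$ and add these bounds. Since $\exp(-a)+\exp(-b)\le1+\exp(-a-b)$ for $a,b\ge0$, we get
\[
\dim Z\le(\lambda+1)\Delta\Big(\rho-1+\exp\Big(-\frac{|\gamma|}{d+m}\Big)\Big).
\]
The pattern is not thin, so the last exponential exceeds $\frac12$. Hence $|\gamma|<d+m$.

Finally, obtain $g$ from $H$ by setting every $z_j'$ to $1$, so that $H=g^{[\gamma]}$. Then
\[
(gc_{ul})^{[\gamma+\bd_{i_u}-\bd_{i_l}]}=H\tilde c_{ul}\in\tilde R,
\]
which gives the stated conclusions.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:evasive}]
By Lemma~\ref{lem:thin} we may assume that no thin pattern occurs. Suppose that $D+1$ distinct labels $(i_u,v_u)$ have all $\varphi(v_u)$ in a subspace of dimension at most $r$. By~\eqref{eq:ind}, the vectors $v_u$ have rank $\rho\le r$ over $\LL$. If $\rho=0$, the indices $i_u$ are distinct and the zero curve hits $D+1\ge t$ lists, a contradiction. Otherwise reorder the labels so that $v_1,\dots,v_\rho$ is a basis of their span. The resulting pattern occurs, so it is not thin. Take $g$ and $\gamma$ from Lemma~\ref{lem:structure}.

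By the degree bounds in that lemma, we can write $gc_{ul}=\chi_{ul}(z_{i_u})$, where $\chi_{ul}\in R[w]$ has degree at most $m$ in $w$ and at most $\gamma_j$ in each $z_j$. There are at most $M\prod_j(\gamma_j+1)\le M2^{d+m}$ monomials with these degrees. So the tuple $(\chi_{u1},\dots,\chi_{u\rho})$ takes at most $\Theta$ values, and some value $(\chi_1,\dots,\chi_\rho)$ is shared by $t$ of the labels. Put
\[
Y(w)=g^{-1}\sum_l\chi_l(w)\,v_l .
\]
Each of these $t$ labels satisfies $v_u=Y(z_{i_u})$. Since the labels are distinct, so are their indices $i_u$. The first $h$ coordinates of $Y$ therefore form a curve that hits $t$ lists, a contradiction.
\end{proof}

It remains to analyze the bilinear tests.

\begin{lemma}\label{lem:bilinear}
Fix $A$ such that $T$ is onto and the conclusion of Lemma~\ref{lem:evasive} holds. With probability $1-O_*(N^{-2})$, the graph built in one run of Step 3 has no nonempty subgraph with at most $K^2$ vertices and minimum degree greater than $D$.
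\end{lemma}

\begin{proof}
Suppose there is such a subgraph. Let $U$ be the span of the vectors $\varphi(v)$ of its labels, and let $\rho=\dim U\le K^2$. The neighbors of each of its vertices span more than $r$ dimensions, so in particular $\rho\ge1$. Choose $\rho$ vertices whose vectors $a_1,\dots,a_\rho$ form a basis of $U$. For the $l$th of them, choose $r$ neighbors with independent vectors $b_{l1},\dots,b_{lr}\in U$. The $\rho r$ tensors $a_l\otimes b_{lj}$ are linearly independent, and all $n_B$ forms vanish on them.

For a fixed system of such vectors, this happens with probability $|\F|^{-n_B\rho r}=N^{-5\rho}$. There are at most $(KN^3)^\rho$ choices of the $a_l$. Given these, each $b_{lj}$ has at most $|\F|^\rho\le|\F|^{K^2}$ possible values, because it lies in their span. The total probability is at most
\[
\sum_{\rho=1}^{K^2}\big(K|\F|^{K^2r}N^{-2}\big)^\rho=O_*(N^{-2}).\qedhere
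\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Completeness is Lemma~\ref{lem:complete}. For a no-instance, apply Lemma~\ref{lem:evasive}, and then Lemma~\ref{lem:bilinear} to each of the $5N$ runs. With probability $1-O_*(1/N)\ge0.9$, every nonempty subgraph of $G$ on at most $K^2$ vertices has a vertex of degree at most $D$. Removing such vertices one at a time gives the bound $D|S|$.
\end{proof}

\section{Reductions to Curve Fitting}

We now encode the problems in our two hypotheses as curve fitting instances. In both reductions, $p$ and $t$ are chosen before $K$. Both use the following fact.

\begin{lemma}\label{lem:integral}
Let $\Lambda$ be $\F_p[z_1,\dots,z_K]$ or $\Z[z_1,\dots,z_K]$. Let $X(w)$ have degree at most $m$ and coefficients in the fraction field of $\Lambda$. If $X(z_i)\in\Lambda$ for $2M$ indices $i$, then $X\in\Lambda[w]$.
\end{lemma}

\begin{proof}
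Let $I$ consist of $M$ of these indices. By Cramer's rule, the denominator of each coefficient divides the product of $z_i-z_{i'}$ over $i<i'$ in $I$. Two disjoint choices of $I$ give coprime products, and $\Lambda$ has unique factorization.
\end{proof}

\subsection{Constraint Satisfaction with a Constant Gap}\label{sec:csp}

\begin{lemma}\label{lem:csp}
Fix $q$ and $\eps$. Given $m$, one can compute $p$ and $t$ such that the following holds for every $K\ge t$ and every $k$ above a computable threshold. A $q$-CSP with $k$ variables over $[n]$ can be mapped to at most $n^{q\sqrt k}$ curve fitting instances of size $N=\lceil(pn)^{6k/M}\rceil$, in time $O_*\big(f(k)\,n^{q\sqrt k+q}N^{O(1)}\big)$. If the CSP is satisfiable, one of them is a yes-instance. If it is $\eps$-unsatisfiable, all of them are no-instances.
\end{lemma}

\begin{proof}
Let $p>m$ be prime, and choose $t\ge2M$ with $(1-M^{-q})^t\le\eps/2$. Call a variable \emph{heavy} if it appears in at least a $k^{-1/2}$ fraction of the constraints, and \emph{light} otherwise. There are at most $q\sqrt k$ heavy variables. We build one instance for each assignment to them.

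We place each light variable $x$ in a cell $(\omega_x,\tau_x)$ of the grid $\{0,\dots,m\}\times\{0,\dots,m\}^K\subseteq\F_p^{K+1}$. An index $i\in[K]$ \emph{sees} $x$ if $(\tau_x)_i=\omega_x$. It \emph{checks} a constraint if it sees all light variables of that constraint. We need a placement with two properties:
\begin{enumerate}
\item[(a)] each cell holds at most $L=\lceil2k/M^{K+1}\rceil$ variables;
\item[(b)] for any $t$ indices, less than an $\eps$ fraction of the constraints is checked by none of them.
\end{enumerate}
Choose the cells independently and uniformly. By Chebyshev's inequality, (a) fails with probability $O_*(1/k)$. The events ``$i$ sees $x$'' are mutually independent, each with probability $1/M$. So for a fixed set of $t$ indices, the unchecked fraction has mean at most $\eps/2$. Its variance is at most $qk^{-1/2}$, since each constraint shares a light variable with at most that fraction of the constraints. By Chebyshev's inequality and a union bound, (b) fails with probability $O_*(k^{-1/2})$. For large $k$ a good placement thus exists, and we find one by exhaustive search. We also take $k\ge M^{K+1}$, so that $L\le3k/M^{K+1}$.

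Identify $[n]$ with a subset of $\F_p^{b}$, where $b=\lceil\log_pn\rceil$, and put $h=Lb$. Split the $h$ coordinates into $L$ blocks of length $b$, and give different blocks to variables in the same cell. Let $S_i$ consist of the vectors $a\in R^h$ with $\deg_i\le2m$ and $\deg_j\le m$ for $j\neq i$ that pass the following test. For each $x$ seen by $i$, read the block of $x$ in $a(\tau_x)$. These values must lie in $[n]$ and, together with the heavy values, must satisfy every constraint checked by $i$. There are at most $p^{2hM^K}\le(pn)^{2LM^K}\le N$ candidates to test.

For any $X\in\F_p[w,z]^h$ and any $x$ seen by $i$, the vector $a=X(z_i,z)$ satisfies
\begin{equation}\label{eq:read}
a(\tau_x)=X(\omega_x,\tau_x).
\end{equation}

\noindent\textbf{Completeness:} Take a satisfying assignment and the instance for its heavy values. By interpolation, there is an $X$ of degree at most $m$ in each variable such that the block of $x$ in $X(\omega_x,\tau_x)$ is the value of $x$, for every light $x$. By~\eqref{eq:read}, this integral curve hits every list.

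\noindent\textbf{Soundness:} Suppose a curve $X$ hits $t$ lists. By Lemma~\ref{lem:integral} it is integral. Give each light $x$ the value in its block of $X(\omega_x,\tau_x)$, or an arbitrary value if that is not in $[n]$. By~\eqref{eq:read}, every constraint checked by one of the $t$ indices is satisfied. By (b), the CSP is not $\eps$-unsatisfiable.
\end{proof}

\subsection{Exact Problems}

All problems in Hypothesis~\ref{hyp:exact} reduce to finding a Boolean zero of one integer polynomial of bounded degree (Lemma~\ref{lem:toequation}). We create the gap for that problem directly.

\begin{lemma}\label{lem:exact}
Fix $q\ge1$. Given $m$, one can compute $p$ and $t$ such that the following holds for every $K\ge t$. Let $Q\in\Z[y_1,\dots,y_n]$ have degree at most $q$ and coefficients of absolute value at most $W\ge2$. Then $Q$ can be mapped to $(nW)^{O_*(1)}$ curve fitting instances of size $N=O_*((M+1)^{2n/M})$, in time $(nW)^{O_*(1)}N^{O(1)}$. If $Q$ has a zero in $\{0,1\}^n$, one of them is a yes-instance. Otherwise all of them are no-instances.
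\end{lemma}

\begin{proof}
Let $p>(M+1)!\,M$ be prime and let $t=M^{2q}\ge2M$. Add unused variables so that $n=hM^{K+1}$. The polynomial $\hat Q=Q^2+\sum_uy_u(y_u-1)$ has degree at most $2q$, and its \emph{integer} zeros are exactly the Boolean zeros of $Q$. Split the variables into blocks $y_\mu\in\Z^h$ indexed by $\mu\in\{0,\dots,m\}^{K+1}$. Grouping monomials by the blocks of their variables, we can write
\begin{equation}\label{eq:blocks}
\hat Q(y)=Q_0+\sum_{\Phi}\Phi(y_{\mu_1},\dots,y_{\mu_\ell}).
\end{equation}
The sum is over $O_*(1)$ integer multilinear forms $\Phi$ on $\Z^h$. Each comes with its own arity $\ell\le2q$ and its own \emph{designated tuple} $(\mu_1,\dots,\mu_\ell)$.

View $\mu$ as the exponent vector of a monomial in $(w,z_1,\dots,z_K)$. For $Y\in\Z[w,z]^h$, let $y_\mu$ be the coefficient of that monomial. Using $\ell$ disjoint copies of the variables, define
\[
\Gamma_{\Phi,Y}=\Phi\big(Y(w^{(1)},z^{(1)}),\dots,Y(w^{(\ell)},z^{(\ell)})\big).
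\]
Its coefficient at the designated tuple is $\Phi(y_{\mu_1},\dots,y_{\mu_\ell})$.

A \emph{guess} is a family of integer polynomials $\Gamma_\Phi$, in the same variables as $\Gamma_{\Phi,Y}$ and of degree at most $m$ in each, whose coefficients at the designated tuples sum to $-Q_0$. We only consider coefficients bounded in absolute value by the sum of the absolute coefficients of all the $\Phi$. This leaves $(nW)^{O_*(1)}$ guesses, and we build one instance for each.

Let $\hat S_i$ consist of the vectors $a\in\Z[z]^h$ with coefficients in $\{0,\dots,M\}$, with $\deg_i\le2m$ and $\deg_j\le m$ for $j\ne i$, such that for every $\Phi$,
\begin{equation}\label{eq:test}
\Phi\big(a(z^{(1)}),\dots,a(z^{(\ell)})\big)=\Gamma_\Phi\big(z_i^{(1)},z^{(1)},\dots,z_i^{(\ell)},z^{(\ell)}\big).
\end{equation}
Let $S_i$ be the reduction of $\hat S_i$ modulo $p$. There are at most $(M+1)^{2hM^K}=(M+1)^{2n/M}$ candidates to test.

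\noindent\textbf{Completeness:} Let $y$ be a Boolean zero, and let $Y$ have the blocks $y_\mu$ as its coefficients. By~\eqref{eq:blocks}, the polynomials $\Gamma_\Phi=\Gamma_{\Phi,Y}$ form a guess. Each coefficient of $Y(z_i,z)$ is a sum of at most $M$ bits, and $Y(z_i,z)$ satisfies~\eqref{eq:test}. So $Y$ modulo $p$ is an integral curve that hits every list.

\noindent\textbf{Soundness:} Suppose a curve hits $S_i$ for all $i$ in a set $I$ of size $t$. Let $a_i\in\hat S_i$ reduce to its value at $z_i$. We first lift the curve to characteristic zero. Take any $M+1$ indices of $I$ and any coordinate $u\in[h]$. The determinant with rows $(1,z_i,\dots,z_i^m,a_{i,u})$ vanishes modulo $p$. Its coefficients have absolute value at most $(M+1)!\,M<p$, so it vanishes over $\Z$. Hence the polynomial $Y$ of degree at most $m$ in $w$ over $\mathbb{Q}(z)$ that interpolates $M$ of the points $(z_i,a_i)$ passes through all $t$ of them. By Lemma~\ref{lem:integral}, $Y\in\Z[w,z]^h$.

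Now regard $\Gamma_{\Phi,Y}-\Gamma_\Phi$ as a polynomial in $w^{(1)},\dots,w^{(\ell)}$ over the domain $\Z[z^{(1)},\dots,z^{(\ell)}]$. It has degree at most $m$ in each of these variables. By~\eqref{eq:test} it vanishes at $(z_i^{(1)},\dots,z_i^{(\ell)})$ for all $i\in I$. Evaluate its $M^\ell\le t$ possible monomials at $M^\ell$ of these points. The resulting square matrix is nonsingular: the coordinates of the points are distinct indeterminates, so different permutations contribute different monomials to the determinant. Therefore $\Gamma_{\Phi,Y}=\Gamma_\Phi$ for every $\Phi$. By~\eqref{eq:blocks} and the definition of a guess, the coefficients $y_\mu$ of $Y$ form an integer zero of $\hat Q$. This is a Boolean zero of $Q$.
\end{proof}

\section{Tight Inapproximability Results}

Say that \emph{curve fitting is easy} if there is a constant $c\ge1$ with the following property. From any $m,p,t$ one can compute a $K\ge t$ for which a single randomized algorithm distinguishes yes-instances from no-instances in time $O_*(N^c)$, with error at most $1/3$.

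\begin{lemma}\label{lem:easy}
If curve fitting is easy, then Hypotheses~\ref{hyp:exact} and~\ref{hyp:gap} are both false.
\end{lemma}

\begin{proof}
In each case we solve all instances produced by the reduction and accept if one is a yes-instance. Taking majorities over logarithmically many repetitions, in the number of instances, keeps the total error below $1/3$. Once $q$ and $\eps$ are fixed, the values $p,t,K$ and all quantities hidden by $O_*$ are computable functions of $m$.

For Hypothesis~\ref{hyp:gap}, let $m=m(k)$ tend to infinity slowly enough that $k$ exceeds the threshold in Lemma~\ref{lem:csp}. Small $k$ are handled by brute force. The running time is $f(k)\cdot n^{O(q\sqrt k+ck/m)}=f(k)\cdot n^{o(k)}$ for a suitable $f$.

For Hypothesis~\ref{hyp:exact}, by Lemma~\ref{lem:toequation} it suffices to handle $W=2^{O(\sqrt n)}$. Let $m=m(n)$ tend to infinity slowly enough that all hidden quantities are at most $\log n$. By Lemma~\ref{lem:exact}, the running time is $2^{O(\sqrt n\log n)}\cdot2^{O(cn\log M/M)}=2^{o(n)}$.
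\end{proof}

\subsection{Densest $k$-Subgraph}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose an FPT algorithm achieves ratio $\alpha(k)=o(k)$ on graphs with a $k$-clique. By repetition, we may assume that it succeeds with probability $0.9$. Given $m,p,t$, compute $D$ from Theorem~\ref{thm:reduction}, and search for a $K\ge t$ with $K-1>2D\alpha(K)$. Such a $K$ exists because $D$ does not depend on $K$.

Map a curve fitting instance to $G$ and run the algorithm on $(G,K)$, stopping it at its time bound. Accept if it returns $K$ vertices that span more than $DK$ edges. A yes-instance is accepted with probability at least $0.8$, since $\binom K2/\alpha(K)>DK$. A no-instance is accepted with probability at most $0.1$. The time is $O_*(N^c)$, where $c$ depends only on the exponent of the algorithm. So curve fitting is easy, and Lemma~\ref{lem:easy} applies.
\end{proof}

\subsection{Smallest $k$-Edge Subgraph and Steiner Problems}

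\begin{proof}[Proof of Corollary~\ref{cor:others}]
Suppose an FPT algorithm achieves ratio $\beta(k)=o(\sqrt k)$ for Smallest $k$-Edge Subgraph, on instances where $k=\binom K2$ and the graph has a $K$-clique. Given $m,p,t$, choose $K\ge t$ with $K\beta(\binom K2)<\binom K2/D$, and run the algorithm on the graph $G$ of Theorem~\ref{thm:reduction}. In the completeness case it finds fewer than $\binom K2/D$ vertices that span at least $\binom K2$ edges. In the soundness case no such set exists. So curve fitting is easy, and Lemma~\ref{lem:easy} applies.

The other two problems follow by known reductions. An FPT $o(\sqrt k)$-approximation for Steiner $k$-Forest~\cite[Theorem~6.2]{HJ06} or for Directed Steiner Network~\cite[proof of Corollary~14]{MRS21} yields a randomized FPT $o(\sqrt k)$-approximation for Smallest $k$-Edge Subgraph on the instances above.
\end{proof}

\appendix
\section{Deferred Proofs}\label{app}

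\begin{proof}[Proof of Proposition~\ref{prop:spch}]
The proof of~\cite[Theorem~8]{MRS21} establishes the following under SPCH. No randomized $f(k)\cdot n^{o(k)}$-time algorithm distinguishes graphs with a $k$-clique from graphs in which any $k$ vertices span at most $k^2/10$ edges.

Given such a graph, color its vertices randomly with $k$ colors~\cite{AYZ95}. Form a 2-CSP with one variable per color. The constraint on each pair of variables requires their values to be adjacent vertices of the corresponding colors. A $k$-clique makes this CSP satisfiable with probability at least $k^{-k}$. In the other case, any assignment satisfies at most $k^2/10\le\frac12\binom k2$ constraints. If Hypothesis~\ref{hyp:gap} failed for $q=2$ and $\eps=\frac12$, then $O(k^k)$ repetitions, with the error suitably reduced, would distinguish the two cases.
\end{proof}

The last lemma is standard. For its treatment of Subset Sum, compare~\cite{ALW14}.

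\begin{lemma}\label{lem:toequation}
Suppose that for every fixed $q$, a randomized $2^{o(n)}$-time algorithm decides whether an integer polynomial of degree at most $q$, with coefficients of absolute value $2^{O(\sqrt n)}$, has a zero in $\{0,1\}^n$. Then Hypothesis~\ref{hyp:exact} is false.
\end{lemma}

\begin{proof}
The size of a cut and the number of satisfied clauses of a $q$-CNF are polynomials of degree $2$ and at most $q$, respectively, with coefficients $n^{O(1)}$. We test each of their $n^{O(1)}$ possible values.

For Subset Sum with items $a_u$ and target $b$, each nonzero number $\sum_ua_uy_u-b$ has $n^{O(1)}$ prime factors. With probability $1-o(1)$, a random prime $P<2^{2n}$ divides none of these at most $2^n$ numbers. Reduce the input modulo $P$, and guess the multiple of $P$ by which the reduced sum exceeds the reduced target. We now have one linear equation with nonnegative $O(n)$-bit coefficients.

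Write these in base $2^{\lceil\sqrt n\rceil}$ and guess the $O(\sqrt n)$ carries, each of which lies in $\{0,\dots,n\}$. Each of the $2^{O(\sqrt n\log n)}$ guesses gives $O(\sqrt n)$ linear equations with coefficients $2^{O(\sqrt n)}$. Moving each equation's terms to one side and summing the squares gives one quadratic polynomial of the required kind.
\end{proof}

\end{document}
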